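# Two-point shortest path queries among polygonal obstacles in $O(n^{6+\varepsilon})$ space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a polygonal domain with $n$ vertices and any number of holes can be stored in $O(n^{6+\varepsilon})$ space so that the exact geodesic distance between any two query points is found in $O(\log n)$ time. The best previous space bounds were $O(n^{10+\varepsilon})$ for this query time and $O(n^{9+\varepsilon})$ for polylogarithmic query time. We also compute the geodesic diameter in $O(n^{6+\varepsilon})$ expected time, improving $O(n^{7.4+\varepsilon})$, and a geodesic center in $O(n^{8+\varepsilon})$ expected time, improving $O(n^{11}\log n)$.

## 1. Introduction

Let $P$ be a closed, connected polygonal domain with $n$ vertices. Let $d(s,t)$ be the length of a shortest path from $s$ to $t$ in $P$.

For a fixed source $s$, the shortest path map answers distance queries in $O(\log n)$ time with linear space [14]. Richer queries, such as the segment and quickest visibility queries of Arkin et al. [1] and Wang [19], build on this map and also need a fixed source. When the source is part of the query, even the distance has been very expensive to obtain. The same difficulty affects the *geodesic diameter* $\max_{s,t}d(s,t)$ and the *geodesic center*, a point minimizing $\operatorname{ecc}(s)=\max_t d(s,t)$.

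| Problem | Earlier bound | Best previous bound | This paper |
|---|---|---|---|
| Space for $O(\log n)$ queries | $O(n^{11})$ [7] | $O(n^{10+\varepsilon})$ [4] | $O(n^{6+\varepsilon})$ |
| Space for $O(\log^2 n)$ queries | $O(n^{10}\log n)$ [7] | $O(n^{9+\varepsilon})$ [4] | $O(n^{6+\varepsilon})$ |
| Time for the diameter | $O(n^{7.73})$ [2] | $O(n^{7.4+\varepsilon})$ [4] | $O(n^{6+\varepsilon})$ |
| Time for a center | $O(n^{12+\varepsilon})$ [3] | $O(n^{11}\log n)$ [20] | $O(n^{8+\varepsilon})$ |

The previous query bounds are due to Chiang and Mitchell [7] and to de Berg, Miltzow and Staals [4]. In 2026, Wang [21] improved several versions of these problems in which points are restricted to the boundary of $P$, but not the general bounds.

Fix any $\varepsilon>0$. We prove the following.

**Theorem 1.** In $O(n^{6+\varepsilon})$ expected time one can build a data structure of size $O(n^{6+\varepsilon})$ that returns $d(s,t)$, for any $s,t\in P$, in $O(\log n)$ worst-case time. A shortest path is reported in additional time proportional to its number of edges.

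**Theorem 2.** The geodesic diameter of $P$ can be computed in $O(n^{6+\varepsilon})$ expected time.

**Theorem 3.** A geodesic center of $P$ can be computed in $O(n^{8+\varepsilon})$ expected time.

**Approach.** As in [4], we use cuttings to reduce a query to lower envelopes of $O(n)$ four-variate functions, one envelope for each pair of planar cells. There can be $n^4$ or more such pairs, so worst-case bounds for the individual envelopes are too expensive. Instead, we count the sets of at most four functions that *tie*, that is, take a common value, somewhere over a pair of cells. There are only about $n^6$ such sets over all pairs together (Section 4). We then give an envelope data structure whose size is nearly linear in the number of ties (Section 5).

The combinatorial analysis adapts the charging scheme of Halperin and Sharir [13, 18] and uses Clarkson–Shor sampling [10]. The search with conflict lists is in the spirit of Clarkson [9].

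## 2. Conventions and standard tools

Call a set, map or predicate *simple* if it is semialgebraic of constant description complexity. We use the usual real RAM, in which operations on $O(1)$ simple objects take constant time.

Fix a small $\delta>0$ and put $r=\lceil n^\delta\rceil$. We write $O^*(X)$ for $O(Xn^{c\delta})$, where $c$ is an absolute constant. The multiplicative constant may depend on $\delta$.

We remove degeneracies by symbolic perturbation. Every test involves $O(1)$ infinitesimals, so it is equivalent to a simple predicate of the unperturbed data.

We use the following known results.

**(T1) Shortest path maps** [14]. The shortest path map of a point $v$ has size $O(n)$ and is computable in $O(n\log n)$ time. Each region is star-shaped about its root $u$, and $d(z,v)=|zu|+d(u,v)$ in that region. Each edge is a segment or an arc of a hyperbola whose foci are the two adjacent roots.

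**(T2) Cuttings** [8, 11]. Suppose $M$ lines cross a triangle. Triangulate, inside it, the arrangement of $O(r\log r)$ randomly chosen lines. With constant probability, each of the $O(r^2\log^2r)$ resulting triangles is crossed by at most $M/r$ lines. By the zone theorem, any simple curve meets the interiors of $O(r\log^2r)$ of these triangles.

**(T3) Multilevel cutting trees** [6]. Suppose each of $M\le n^{O(1)}$ objects has $j=O(1)$ associated halfplanes. A query specifies $j$ points and selects the objects whose $i$th halfplane contains the $i$th point for all $i$. In $O^*(M^2)$ expected time one can build canonical subsets of total size $O^*(M^2)$ such that every answer is a union of $O(1)$ of them, found in $O(\log n)$ time.

**(T4) Point location.** Given $M$ simple predicates on $\mathbb R^4$, after $M^{O(1)}$ preprocessing one can locate a point, in $O(\log M)$ time, in a cell on which all the predicates are constant [5]. In the plane, $O(M\log M)$ preprocessing gives $O(\log M)$ query time for $M$ disjoint trapezoids with simple curved sides [17], and for nearest neighbors among $M$ additively weighted points [12].

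**(T5) Parametric search** [15]. Suppose an algorithm with running time $T$ compares a parameter $L$ with an unknown threshold. Suppose it depends on $L$ only through simple tests, made in polylogarithmically many parallel rounds. Then the threshold can be computed in $T\log^{O(1)}T$ time.

## 3. Functions and cells

For vertices $u,v$ of $P$, possibly equal, put
$$f_{uv}(s,t)=|su|+d(u,v)+|vt|.$$

**Lemma 4.** In $O(n^2\log n)$ time one can compute, for every vertex $v$, a family $\mathcal T_v$ of $O(n)$ closed triangles in $P$. Each triangle is labelled by a vertex of $P$ that is one of its corners. Let $S_{uv}$ be the union of the triangles of $\mathcal T_v$ labelled $u$. Then:

1. Every point is interior to at most two triangles of $\mathcal T_v$.
2. If $s,t\in P$ do not see each other, then
$$d(s,t)=\min\{f_{uv}(s,t): s\in S_{uv},\ t\in S_{vu}\}. \tag{1}$$

*Proof.* In the shortest path map of $v$, join each root to the vertices of its region. This partitions $P$ into $O(n)$ sectors. A sector with a straight far side is a triangle, which we label by its root.

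The two sectors incident to a hyperbolic edge together form a quadrilateral $Q$. For each of their two roots $u$, split the part of $Q$ visible from $u$ within $Q$ into $O(1)$ triangles with corner and label $u$. These triangles cover the sector of $u$. Property 1 follows.

Every term in (1) is the length of a path in $P$. For equality, take a shortest path from $s$ to $t$, with first vertex $u$ and last vertex $v$. Let $u'$ be the root of a sector containing $s$ in the map of $v$. Then
$$|su|+d(u,v)=d(s,v)=|su'|+d(u',v).$$
Unless $s$ lies on one of finitely many curves, this forces $u=u'$, so $s\in S_{uv}$. Likewise $t\in S_{vu}$. Thus (1) holds on a dense set of mutually invisible pairs. It extends to all of them because $d$ is continuous and the finitely many sets $S_{uv}$ are closed. ∎

**The hierarchy.** Consider the multiset of $O(n^2)$ lines supporting the edges of all these triangles. Start with a triangle containing $P$ in its interior, and apply (T2) repeatedly until no cell is crossed by a line. This gives a hierarchy of triangular *cells* with $O(1/\delta)$ levels.

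For a cell $\sigma$ on level $i$, put $\rho_\sigma=r^i$. Always $\rho_\sigma=O^*(n^2)$. On the level with parameter $\rho$:

- there are $O^*(\rho^2)$ cells;
- each cell is crossed by $O(n^2/\rho)$ lines;
- a simple curve meets the interiors of $O^*(\rho)$ cells, which can be listed in $O^*(\rho)$ time by descending the hierarchy.

A triangle is *canonical* at $\sigma$ if it contains $\sigma$ but not the parent of $\sigma$. Define
$$A_\sigma=\{f_{uv}:\text{a triangle of }S_{uv}\text{ is canonical at }\sigma\},$$
$$B_\tau=\{f_{uv}:f_{vu}\in A_\tau\},\qquad G_{\sigma\tau}=A_\sigma\cap B_\tau .$$

Put $m_\sigma=|A_\sigma|=|B_\sigma|$. Lemma 4 gives $m_\sigma\le2n$. A canonical triangle has an edge line crossing the parent cell, so $m_\sigma=O^*(n^2/\rho_\sigma)$. Summing over all cells gives
$$\sum_\sigma m_\sigma^2=O^*(n^4),\qquad \sum_\sigma m_\sigma^3\rho_\sigma=O^*(n^6),\qquad \sum_\sigma m_\sigma^4=O^*(n^6). \tag{2}$$

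Suppose $s$ lies on no cell boundary. A triangle containing $s$ contains the bottom-level cell of $s$, so it is canonical at some cell containing $s$. Hence, for mutually invisible $s,t$ off the cell boundaries,
$$d(s,t)=\min_{\sigma\ni s,\ \tau\ni t}\ \min_{f\in G_{\sigma\tau}}f(s,t). \tag{3}$$
The outer minimum has $O(1)$ terms.

**Perturbation.** In Sections 4–6 we make three infinitesimal perturbations, each infinitely smaller than the preceding one.

1. Query points are moved to generic interior points of $P$.
2. Each cell is shrunk to a closed triangle in its interior. The sets $A_\sigma$ and $B_\sigma$ remain defined by the original cells.
3. Each function $f_{uv}$ receives an independent additive constant.

A perturbed query point lies in the shrunken copy of every cell that contains it. By continuity, a function minimizing (3) after perturbation gives the exact distance for the original query.

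By Sard's theorem, the additive constants are *generic* in the following sense. Wherever $j$ functions tie on a face of $\sigma\times\tau$, their $j-1$ differences have independent differentials along that face. In addition, their tie set has codimension at least $j-1$ in each of $\mathbb R^4$, $\partial\sigma\times\mathbb R^2$ and $\mathbb R^2\times\partial\tau$.

## 4. There are few ties

Let $W_{\sigma\tau}$ be the number of sets $F\subseteq G_{\sigma\tau}$ with $2\le|F|\le4$ that tie somewhere in $\sigma\times\tau$. The tie need not be on the lower envelope.

**Lemma 5.** We have $\sum_{\sigma,\tau}W_{\sigma\tau}=O^*(n^6)$. All the corresponding triples $(\sigma,\tau,F)$ can be listed in $O^*(n^6)$ time.

*Proof.* We generate a superset of the triples and test each one. Let $Z\subseteq\mathbb R^4$ be the tie set of $F$, and suppose it meets $\sigma\times\tau$. Recall that a point lies in $O(1)$ cells and that a simple set has $O(1)$ components.

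*Four functions.* Either $Z$ meets $\partial\sigma\times\tau$, or it meets $\sigma\times\partial\tau$, or one of its components lies in $\sigma\times\tau$.

Given $\sigma$ and $F\subseteq A_\sigma$, the set $Z\cap(\partial\sigma\times\mathbb R^2)$ consists of $O(1)$ points. These points, together with one point from each component of $Z$, leave $O(1)$ choices for $\tau$ in the first and third cases. The second case is symmetric to the first. The total is $O(\sum m_\sigma^4)$.

*Three functions.* By symmetry assume $\rho_\tau\le\rho_\sigma$.

If $Z$ meets $\partial\sigma\times\tau$, then $\tau$ meets the projection of the simple curve $Z\cap(\partial\sigma\times\mathbb R^2)$. Given $\sigma$ and $F\subseteq A_\sigma$, there are $O^*(\rho_\sigma)$ such cells $\tau$. This contributes $O^*(\sum m_\sigma^3\rho_\sigma)$.

Otherwise, $\sigma\times\tau$ contains a whole component of $Z\cap(\mathbb R^2\times\partial\tau)$ or a whole component of $Z$. Given $\tau$ and $F\subseteq B_\tau$, this leaves $O(1)$ choices for $\sigma$.

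*Two functions.* Their difference has the form $g(s)-h(t)$. The intervals $g(\sigma)$ and $h(\tau)$ intersect, so one contains an endpoint of the other. By symmetry, assume $h(\tau)$ contains an endpoint $c$ of $g(\sigma)$.

Then $\tau$ meets $\{h=c\}$. This is a simple curve, since genericity excludes $h\equiv c$. Given $\sigma$ and $F\subseteq A_\sigma$, there are $O^*(n^2)$ such cells $\tau$. This contributes $O^*(n^2\sum m_\sigma^2)$.

By (2), every contribution is $O^*(n^6)$. ∎

## 5. An envelope structure whose size depends on the ties

In this section $\sigma,\tau$ are closed triangles and $K=\sigma\times\tau$. The set $G$ consists of $m\le2n$ functions
$$f_a(s,t)=|su_a|+c_a+|v_at|$$
with generic constants $c_a$. We identify functions with their indices and assume:

- **(A1)** No $u_a$ lies in $\sigma$, and no $v_a$ lies in $\tau$.
- **(A2)** For every $z\in\tau$, the unit vectors $\nu_a(z)=(z-v_a)/|z-v_a|$ are distinct.
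- **(A3)** For each edge of $\tau$, all the $v_a$ lie in one closed halfplane bounded by its line.

**Proposition 6.** Suppose we are given the $W$ nonempty subsets of $G$ of size at most four that tie in $K$, including the singletons. In $O^*(W)$ space and expected time we can build a structure that finds a smallest function of $G$ at any point of $K$ in $O(\log n)$ time.

### 5.1 Counting vertices

A *tie curve* is the set where $j$ given functions tie on a $j$-dimensional face of $K$, for $1\le j\le4$. A *tie vertex* is a tie of $j+1$ functions on a $j$-dimensional face, for $0\le j\le4$. There are $O(W)$ tie curves, and $O(W)$ tie vertices involving at most four functions.

The remaining tie vertices are the *5-ties*. By genericity they lie in the interior of $K$, no six functions tie, and any five functions tie at most $q=O(1)$ times. The *depth* of a tie is the number of functions strictly below its common value.

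Let $x$ denote the first coordinate of $s$. "Left" and "right" refer to $x$. Cut every tie curve into $O(1)$ *arcs* on which $x$ is constant or strictly monotone.

**Lemma 7.** Let five functions $F$ tie at $p$. For at least two $b\in F$, the tie curve of $F\setminus\{b\}$ crosses the hyperplane $x=x(p)$ transversally at $p$, with $f_b$ above the other four just to the left and below them just to the right.

*Proof.* Let $e_b$ be the tangent vector of this curve along which $f_b$ increases at unit rate relative to the other four functions. We need two indices $b$ with $x(e_b)<0$.

Fix $a\in F$. The vectors $e_b$ with $b\ne a$ form the basis dual to the differentials of the functions $f_b-f_a$. Let $w$ be the direction that fixes $s$ and moves $t$ toward $v_a$. Along $w$, the derivative of $f_b-f_a$ is $1-\nu_a\cdot\nu_b>0$. Hence $w$ is a strictly positive combination of this basis.

We have $x(w)=0$, and $x$ does not vanish on the whole basis. So $x(e_b)<0$ for some $b\ne a$. Since $a$ was arbitrary, there are at least two such indices. ∎

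**Lemma 8.** If $Y$ four-element subsets of $G$ tie in $K$, then for $k\ge2$ there are $O(kYm^\delta)$ 5-ties of depth at most $k$.

*Proof.* Assume $Y>0$. The *index* of a 5-tie is the number of ties of the same five functions strictly to its right. For $H\subseteq G$, let $V_j^{\le k}(H)$ count the 5-ties of $H$ with index less than $j$ and depth at most $k$ in $H$. Write $V_j=V_j^{\le0}$. Thus $V_0=0$, and $V_q$ counts all 5-ties of depth zero. Let $Y(H)$ count the tying quadruples of $H$.

From each tie counted by $V_j(H)$, choose $b$ as in Lemma 7 and walk right along the corresponding arc. Stop as soon as

- the arc ends,
- $f_b$ ties with the other four functions again, or
- $k$ further 5-ties have been reached on the arc.

In the interior of the walk, $f_b$ is strictly below the four functions. No other walk on this arc can start there, so walks on the same arc have disjoint interiors. Consequently, $O(Y(H))$ walks stop for the first reason, and each 5-tie is reached by $O(1)$ walks.

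Every 5-tie reached has depth at most $k$. A walk stopping for the second reason ends at a tie of smaller index. Therefore
$$V_j(H)=O\Big(Y(H)+V_{j-1}^{\le k}(H)+\tfrac1kV_q^{\le k}(H)\Big). \tag{4}$$

Let $H_\theta$ retain each function independently with probability $\theta$. A 5-tie of depth at most $k$ becomes a depth-zero tie of $H_{1/k}$ with probability at least $k^{-5}(1-1/k)^k$. Its index does not change. So
$$V_j^{\le k}(H)\le4k^5\,\mathbb E\,V_j(H_{1/k}). \tag{5}$$

Put $\psi_j(\theta)=\mathbb E\,V_j(G_\theta)/(\theta^4Y)$. Since $\mathbb E\,Y(G_\theta)=\theta^4Y$, inequalities (4) and (5) give an absolute constant $C$ such that, for all $k\ge 2$,
$$\psi_j(\theta)\le C\big(1+k\,\psi_{j-1}(\theta/k)+\psi_q(\theta/k)\big). \tag{6}$$
There are at most $qYm$ 5-ties in all, so also $\psi_j(\theta)\le qm\theta$.

Set $\beta_q=1$. For $j=q,\dots,1$, choose an integer $k_j\ge2$ with $Ck_j^{-\delta}\le\beta_j/3$, and set $\beta_{j-1}=\beta_j/(3Ck_j)$. Choose $B$ with $B\beta_j\ge\max(q,3C)$ for all $j$. We claim that
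$$\psi_j(\theta)\le B\beta_j(m\theta)^\delta .$$
This holds when $m\theta\le1$ or $j=0$. Otherwise, use induction on $\lceil\log_2(m\theta)\rceil$ and apply (6) with $k=k_j$. Each of the three terms is at most a third of the claimed bound.

Finally, (5) gives $V_q^{\le k}(G)\le4kY\psi_q(1/k)=O(kYm^\delta)$. ∎

### 5.2 The diagram for a fixed source

Fix $s\in\sigma$ and $a\in G$. A *wall* $b$ of $a$ is one of the following.

- Another function. We put $g_b(z)=f_b(s,z)-f_a(s,z)$.
- An edge of $\tau$. We let $g_b$ be the signed distance to its line, positive inside $\tau$.

Let $\gamma_b=\{z\in\tau:g_b(z)=0\}$. For distinct walls $b,c$, let $\phi_{bc}$ be the intersection of $\tau$ with those of $b,c$ that are edges.

**Lemma 9.**

1. The gradients $\nabla g_b$ and $\nabla g_c$ are independent throughout $\phi_{bc}$.
2. Each $\gamma_b$ is empty, a point, or a single arc.
3. For a function wall $c$, the function $g_c$ is strictly monotone along every $\gamma_b$ with $b\ne c$. Within $\tau$, it strictly decreases along every ray from $v_a$.

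*Proof.* (1) For two function walls the gradients are $\nu_b-\nu_a$ and $\nu_c-\nu_a$, and three distinct points of a circle are not collinear. On an edge of $\tau$, (A2) and (A3) imply that the vectors $\nu_a,\nu_c$ have different components along the edge. The case of two edges is clear.

(2) Let $b$ be a function wall. Then $g_b$ has no critical point in $\tau$ and has nonzero derivative along each edge. Its extrema are therefore attained only at two corners, and it is strictly monotone on both boundary paths between them. A non-extreme level set is thus a compact one-dimensional manifold with exactly two endpoints. It contains no loop, since a loop would enclose a critical point.

(3) The first claim follows from parts 1 and 2. Along a ray from $v_a$, the derivative of $g_c$ is $\nu_c\cdot\nu_a-1<0$. ∎

A *corner type* is a pair $(F,\phi)$, where $\phi$ is $\tau$, an edge of $\tau$, or a vertex of $\tau$, and $F$ consists of $\dim\phi+1$ functions. Two walls $b,c$ of $a$ determine a corner type: take $\phi=\phi_{bc}$, and let $F$ consist of $a$ and the function walls among $b,c$.

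By Lemma 9, for each $s$ the set $F$ ties at no more than one point $z(s)\in\phi$. If this point is in the relative interior of $\phi$, it persists and moves continuously under small changes of $s$, by the implicit function theorem.

### 5.3 The data structure

**A random tree.** Put $\kappa=\lceil C'r\log n\rceil$ for a large constant $C'$. Starting with $G$, split each set of more than $\kappa$ functions into $r$ children, assigning functions independently and uniformly. Write $R^+$ for the parent of a node $R$. With high probability the tree has height $O(1/\delta)$ and satisfies:

> (∗) For every non-root node $R$ and every $p\in K$, at most $\kappa$ functions of $R^+$ are strictly below $\min_{a\in R}f_a(p)$.

The height bound follows from Chernoff's inequality. For (∗), note that the functions have only $n^{O(1)}$ different orderings over $K$. For each ordering, $R$ misses the first $\kappa$ functions of $R^+$ with probability at most $e^{-\kappa/r}$. These properties affect only efficiency. We restart if the height or the construction time exceeds its bound.

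Call a tie among functions of $R^+$ *$R$-free* if no function of $R$ is strictly below it. By (∗), such a tie has depth at most $\kappa$ in $R^+$. Let $W(R^+)$ be the number of the given tying sets contained in $R^+$. By Lemma 8, there are $O^*(W(R^+))$ $R$-free tie vertices.

**Planar maps.** Fix a non-root node $R$ and a corner type $(F,\phi)$, where $F\subseteq R$ is a tying set. Let $Q$ be the closed set of those $s\in\sigma$ for which $z(s)$ exists and the tie at $(s,z(s))$ is $R$-free. For $s\in Q$, define the *conflict list*
$$\Lambda(s)=\{c\in R^+: f_c\text{ is strictly below the functions of }F\text{ at }(s,z(s))\}.$$
By (∗), it has at most $\kappa$ elements.

Project to the $s$-plane the $R$-free portions of these tie curves:

- those of $F$ on $\partial\sigma\times\phi$ and on $\sigma\times\partial\phi$;
- those of $F\cup\{c\}$ on $\sigma\times\phi$, for $c\in R^+\setminus F$.

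Form the trapezoidal decomposition of the projected curves. A point of $Q$ on none of these curves has a neighborhood in $Q$ on which $\Lambda$ is constant. As $Q$ is closed, each open trapezoid either misses $Q$ or lies in $Q$ and has a constant conflict list. We keep the trapezoids in $Q$, together with their lists.

Since $z(s)$ is unique, projected curves meet only at projections of $R$-free tie vertices. The endpoints of the free portions are also such vertices. Each tie curve and tie vertex is used by $O(1)$ corner types. Hence $R$ has $O^*(W(R^+))$ trapezoids in total. Nodes on one level of the tree are disjoint and have at most $r$ children each, so the whole tree has $O^*(W)$ trapezoids.

**Tables.** For each stored list $\Lambda$ and each $a\in F$, use (T4) to build a table of size $\kappa^{O(1)}$ answering two questions about a query $(s,t)$:

- Which function of $\Lambda$ is smallest at $(s,t)$?
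- Which function of $\Lambda$, if any, first ties with $f_a$ when $t$ moves directly away from $v_a$?

Both answers are determined by $O(\kappa^2)$ simple predicates. Build the same tables for each leaf of the tree and each function $a$ in that leaf.

**Finding the ends of a wall.** For $a\in R$, let
$$C(a,R,s)=\{z\in\tau:f_a(s,z)\le f_c(s,z)\text{ for all }c\in R\}.$$
Its walls are the edges of $\tau$ and the other functions of $R$. By Lemma 9, its intersection with a wall curve $\gamma_b$ is connected. For generic $s$, this intersection is empty or is an arc whose two ends each lie on exactly one other wall.

The sign of $\det(\nabla g_b,\nabla g_c)$ is constant on $\phi_{bc}$ and independent of $s$. It determines which of the two ends a wall $c$ can define. So, for fixed $R,a,b$ and a fixed sign, the stored trapezoids for the different walls $c$ are disjoint.

Put each nonempty collection of this kind in a planar point-location structure. Every trapezoid occurs in $O(1)$ collections. Given $R,a,b,s$, we can now retrieve the conflict lists $\Lambda_1,\Lambda_2$ of both ends in $O(\log n)$ time. The total space is $O^*(W)$.

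### 5.4 Queries

Move the query to a generic point of $K$ by a further, smaller infinitesimal. A minimizer there is also a minimizer at the original point.

**Lemma 10.** Let $a$ be the smallest function of $R$ at $(s,t)$. Move from $t$ directly away from $v_a$ until first meeting a wall $b$ of $C(a,R,s)$, at a point $z$. Let $\Lambda_1,\Lambda_2$ be the conflict lists at the ends of $C(a,R,s)\cap\gamma_b$. Every function of $R^+$ that is strictly below $f_a$ somewhere on $\{s\}\times\overline{tz}$ belongs to $\Lambda_1\cup\Lambda_2$.

*Proof.* Let $c$ be such a function. By Lemma 9, $g_c$ decreases from $t$ to $z$, so $g_c(z)<0$. It is also monotone along $\gamma_b$, so it is negative at one of the two ends. ∎

We use two procedures. At a leaf, each is a table lookup, with the three edges of $\tau$ checked directly.

**Shoot$(a,R^+)$** assumes that $a$ is smallest in $R^+$ at $(s,t)$. It returns the first wall of $C(a,R^+,s)$ met by the ray.

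1. Let $R$ be the child containing $a$, and compute $b=\mathrm{Shoot}(a,R)$.
2. Retrieve $\Lambda_1,\Lambda_2$ for $R,a,b,s$.
3. Using their tables, return the first wall met among $\{b\}\cup\Lambda_1\cup\Lambda_2$.

**Min$(R^+)$** returns the smallest function of $R^+$ at $(s,t)$.

1. Choose any child $R$. Compute $a=\mathrm{Min}(R)$ and $b=\mathrm{Shoot}(a,R)$.
2. Retrieve $\Lambda_1,\Lambda_2$ for $R,a,b,s$.
3. Using their tables, return the smallest function among $\{a\}\cup\Lambda_1\cup\Lambda_2$.

Lemma 10 proves both procedures correct. A call to $\mathrm{Min}(G)$ makes $O(1/\delta^2)$ lookups, so it takes $O(\log n)$ time.

### 5.5 Construction

We work bottom-up. When we build the maps for a child $R$ of $R^+$, Min is already available for all proper descendants of $R^+$. In particular, one query tests whether a tie is $R$-free.

The tie curves, and the tie vertices with at most four functions, come directly from the given list. We find the $R$-free 5-ties by sweeping in $x$.

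Call a strictly monotone arc of four functions *active* when its point on the sweep hyperplane is $R$-free. For each triple of functions, maintain the active arcs involving that triple, sorted by the second coordinate of $s$. The events are arc endpoints and meetings of arcs currently adjacent in one of these lists.

At an event, remove the $O(1)$ arcs involved. At a 5-tie, these are the arcs of all five quadruples. Then insert those that are active immediately to the right, as determined by Min queries. Events with equal $x$ are processed together.

Activity and order can change only at arc endpoints and at $R$-free 5-ties. It therefore suffices to show that every $R$-free 5-tie $p$ is detected. By Lemma 7, two of its arcs approach $p$ from the left with the omitted function above the other four. Both are active just before $p$, and they share a triple. The tie set of that triple projects injectively to the $s$-plane, and no sixth function ties at $p$. So no other arc in the triple's list converges to the same position. The two arcs are thus adjacent just before $p$, and $p$ is detected.

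Conversely, every meeting processed is an $R$-free 5-tie. The sweep therefore takes $O^*(W(R^+))$ time.

Now cut all tie curves at their $R$-free vertices and test one point of each piece. This gives the free portions, and planar sweeps give the trapezoids. Test one point of each trapezoid for membership in $Q$.

To compute the conflict list at that point, descend from $R^+$, entering a child only if its minimum is below the value of the tie. At most $\kappa$ functions are reported, so this takes $O^*(1)$ time. Each table also takes $O^*(1)$ time to build. Summing over the tree proves Proposition 6. ∎

## 6. Proof of Theorem 1

Mutual visibility can be tested in $O(\log n)$ time with $O(n^2)$ space [16]; see also [4]. By (3), it remains to minimize over $G_{\sigma\tau}$ for given cells $\sigma\ni s$ and $\tau\ni t$.

Call a function of $G_{\sigma\tau}$ *tied* if it ties with another function of $G_{\sigma\tau}$ somewhere in $\sigma\times\tau$.

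**Tied functions.** There are at most $2W_{\sigma\tau}$ of them. By Lemma 4, each vertex $v$ is the last vertex of at most two functions $f_{uv}\in A_\sigma$. We can therefore split the tied functions into $O(1)$ classes, each having distinct last vertices and satisfying (A3).

Condition (A1) holds because the shrunken cells lie in the interior of $P$. For (A2), note that each last vertex $v$ is a corner of a triangle in $P$ whose interior contains the shrunken $\tau$. Thus no other vertex of $P$ lies on a segment from $v$ to a point of $\tau$.

Build the structure of Proposition 6 for each class. Store the pairs $(\sigma,\tau)$ with $W_{\sigma\tau}>0$ in a search tree. By Lemma 5, the total space and expected time are $O^*(n^6)$.

**Untied functions.** Fix a point $s_\sigma$ in each shrunken cell $\sigma$. If an untied function is smallest at $(s,t)$, then it is the unique smallest function on the whole connected set $\sigma\times\tau$. So we can find it by minimizing over $G_{\sigma\tau}$ at $(s_\sigma,t)$.

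For this we build one structure per cell $\sigma$, shared by all $\tau$. Its objects are the $O(nm_\sigma)$ triangles of the sets $S_{vu}$ with $f_{uv}\in A_\sigma$. Each carries the function $f_{uv}(s_\sigma,\cdot)$, which is an additively weighted distance to $v$.

A triangle is canonical at $\tau$ exactly when it contains the three corners of the original $\tau$ and misses some corner of its parent. This is a disjunction of $O(1)$ conditions of the form in (T3). Apply (T3), and store a weighted nearest-neighbor structure for each canonical subset. A query $(\tau,t)$ takes $O(\log n)$ time. By (2), the total space and expected time are
$$O^*\Big(\sum_\sigma(nm_\sigma)^2\Big)=O^*(n^6).$$

**Answering a query.** For each of the $O(1)$ pairs in (3), query both kinds of structure and evaluate the returned functions at $(s,t)$. They all belong to $G_{\sigma\tau}$, and one of them minimizes over it.

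The overall winner $f_{uv}$ gives $d(s,t)$. A shortest path consists of $\overline{su}$, a shortest path from $u$ to $v$, and $\overline{vt}$. The middle part is read from a stored shortest path tree. Taking $\delta$ small enough in terms of $\varepsilon$ completes the proof. ∎

## 7. The geodesic diameter

From now on, functions and cells are unperturbed. Give $f_{uv}$ the domain $S_{uv}\times S_{vu}$. Add the function $f_0(s,t)=|st|$, whose domain is the set of mutually visible pairs. A function is *tight* at $p$ if its domain contains $p$ and $f(p)=d(p)$.

**Lemma 11.** For every $p'\in P\times P$ sufficiently close to $p$, we have $d(p')=f(p')$ for some $f$ tight at $p$.

*Proof.* By Lemma 4, some function is tight at every point. There are finitely many functions, and each is tight on a closed set. ∎

*Proof of Theorem 2.* Let $D$ be the diameter. Call the vertices of $P$ and the corners of the triangles of Lemma 4 *special* points. Using (T1), compute their largest eccentricity $L_0$ in $O(n^3\log n)$ time. It is at least the Euclidean diameter of $P$.

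For $L>L_0$, let $X_L=\{p\in P\times P:d(p)\ge L\}$. The two points of any pair in $X_L$ are mutually invisible, and neither is special. We construct $O(n^6)$ candidate points, one of which lies in $X_L$ whenever $X_L$ is nonempty.

**Systems.** A *system* is a set of at most four equations consisting of:

- equations $f_{uv}(s,t)=L$, for pairs whose sets $S_{uv}$ share a non-special point;
- at most one equation placing $s$ on the line of an edge of $P$;
- at most one such equation for $t$.

A triangle containing a non-special point contains a half-disk around it. By Lemma 4, such a point lies in at most four triangles of each $\mathcal T_v$. The overlay of any $j\le4$ families $\mathcal T_v$ has complexity $O(n^2)$. Hence there are $O(n^{j+2})$ choices of $j$ equations of the first kind. Each remaining equation has $O(n)$ choices. So there are $O(n^6)$ systems, and the overlays list them in $O^*(n^6)$ time.

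**Candidates.** Fix a generic vector $\ell\in\mathbb R^4$, symbolically. A *candidate* of a system is a solution at which the gradients of its equations are independent and have $\ell$ in their span.

For a system of $j$ equations, the triples $(p,L,\ell)$ with this property form a simple set of dimension at most $(5-j)+j=5$. Its projection to $(L,\ell)\in\mathbb R^5$ has finite generic fibers. Thus, for all but finitely many $L$, each system has $O(1)$ candidates. They are simple functions of $L$.

Suppose $X_L\neq\emptyset$, and let $p$ minimize $\ell\cdot p$ over this compact set. By Lemma 11, $p$ is also a local minimizer over $P\times P$ subject to $f\ge L$ for all $f$ tight at $p$. These functions are smooth at $p$. Near $p$, the set $P\times P$ is described by at most two linear inequalities, with independent normals $w_j$. The Fritz John conditions give
$$\lambda_0\ell=\sum_i\lambda_i\nabla f_i(p)+\sum_j\mu_jw_j .$$
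Here the multipliers are nonnegative and not all zero, and the sums range over constraints that hold with equality.

The case $\lambda_0=0$ occurs for only finitely many $L$. Indeed, in that case we may normalize $\sum_i\lambda_i=1$. For a fixed set of constraints, along any smooth path of solutions $(p,L,\lambda,\mu)$ we have
$$L'=\sum_i\lambda_i\nabla f_i\cdot p'=-\sum_j\mu_jw_j\cdot p'=0 .$$
So $L$ is constant on each of the finitely many components of this semialgebraic solution set.

For all other $L$, the vector $\ell$ lies in the span of at most four independent constraint gradients. These constraints form a system, and $p$ is one of its candidates.

**Search.** For all but finitely many $L>L_0$, we can therefore decide whether $X_L\ne\emptyset$ by $O(n^6)$ independent tests of the form "$p\in P\times P$ and $d(p)\ge L$". Running these tests infinitesimally above any given $L\ge L_0$ avoids the exceptional values and decides whether $D>L$.

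By Theorem 1, the tests run in $O(\log n)$ parallel rounds of simple predicates. If $D>L_0$, parametric search (T5) finds $D$ in $O^*(n^6)$ time. ∎

## 8. The geodesic center

*Proof of Theorem 3.* We first decide, for a given $L>0$, whether some $s\in P$ has $\operatorname{ecc}(s)<L$. The set of such points is relatively open in $P$, so it has interior if it is nonempty.

Take a level of the hierarchy with $O^*(n^2)$ cells, each crossed by $O(n)$ lines, and treat each cell $\sigma$ separately. Only $O(n)$ triangles of Lemma 4 meet its interior. Hence there is a set $E$ of $O(n)$ functions, including $f_0$, that contains every function tight at a pair $(s,t)$ with $s\in\operatorname{int}\sigma$.

**Witnesses.** For fixed $s$, each equation $f(s,t)=L$ with $f\in E$ defines a circle in the $t$-plane, possibly empty or degenerate. A *witness* is one of the following:

- a vertex of $P$;
- an intersection point of two of these circles with different centers;
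- an intersection point of one circle with the line of an edge of $P$.

The witnesses are given by $O(n^2)$ simple partial maps $t_i(s)$.

Let $s\in P\cap\operatorname{int}\sigma$. We claim that if $X=\{t\in P:d(s,t)\ge L\}$ is nonempty, then it contains a witness. Take an extreme point $t\in X$ of the convex hull of $X$, and suppose it is not a vertex of $P$. Then $d(s,t)=L$, since otherwise $X$ would contain a short segment centered at $t$.

By Lemma 11, near $t$ the set $X$ contains all points of $P$ outside the open disks of the tight functions. These disks have positive radius. If only one distinct circle or edge were involved, $X$ would contain a short tangent segment centered at $t$, contradicting extremality. So at least two are involved, and $t$ is a witness.

Let $U_i$ consist of all points outside $P\cap\operatorname{int}\sigma$, together with those $s$ for which $t_i(s)$ is defined, lies in $P$, and satisfies $d(s,t_i(s))\ge L$. By the claim, we must decide whether the sets $U_i$ leave an open set uncovered.

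**The boundary of each $U_i$ lies on $O(n)$ simple curves.** There is a family $\Gamma_i$ of $O(n)$ simple curves, including the edges of $P$ and $\sigma$, away from which the following hold locally:

- $t_i$ is undefined or continuous;
- for each edge of $P$, the truth of "$t_i(s)$ lies on this edge" is constant;
- for each $f\in E$, the sign of $f(s,t_i(s))-L$ is constant.

Away from these curves, membership of $t_i(s)$ in $P$ is locally constant. So is the sign of $d(s,t_i(s))-L$. If that sign is nonzero, this follows from continuity. If it is zero, every tight function remains equal to $L$ nearby, and Lemma 11 applies. Hence $\partial U_i\subseteq\bigcup\Gamma_i$.

**Testing coverage.** There are $O(n^3)$ curves in all. An open set is uncovered exactly when some face of their arrangement is uncovered. Such a face borders one side of some curve.

For each curve and each $i$, cut the curve by $\Gamma_i$ into $O(n)$ pieces. On each side of each piece, test membership in $U_i$ at one infinitesimally displaced point, using Theorem 1. Then sort the covered intervals along each side of the curve and look for a gap.

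This uses $O(n^3\cdot n^2\cdot n)=O(n^6)$ distance queries per cell, and $O^*(n^8)$ time over all cells. With sorting networks, the tests depending on $L$ form polylogarithmically many rounds.

Parametric search (T5) therefore finds $L^*=\min_s\operatorname{ecc}(s)$ in $O^*(n^8)$ time. Running the decision procedure infinitesimally above $L^*$ gives a point in an uncovered gap. Its limit as the infinitesimals tend to zero is a center, because $\operatorname{ecc}$ is continuous. ∎

We do not claim that these exponents are optimal. No matching lower bounds are known.
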